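\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\down}{{\downarrow}}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
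\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{Science Fiction for Successors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1999 Bergeron and Garsia observed that Garsia--Haiman modules seem to behave like a Boolean lattice in two situations: when the partitions are the predecessors of a fixed partition, and when they are its successors. The first case was recently proved by Guo, Kang, Su and Xiong. In this paper we prove the second. We consider a weighted subtraction like the one that Dahlberg, She and van Willigenburg use to compare chromatic symmetric functions, iterate it on Macdonald polynomials, and lift each step to an exact sequence on the Hilbert scheme of points. We show that the modules of the successors have a common basis, we determine the bigraded character of every piece of the lattice they generate, and we deduce that the iterated subtractions are Schur-positive. We also find that the intersection of $d$ successor modules has dimension $n!\int_0^1\prod_{j=1}^{d-1}(1-z/j)\,dz$, in contrast with the value $n!/d$ for predecessors.
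\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Garsia and Haiman~\cite{GH} attached to each partition $\mu$ of $n$ a bigraded $\fS_n$-module $M_\mu$ of polynomials. Haiman~\cite{H01} proved that it has dimension $n!$ and that its Frobenius characteristic is the modified Macdonald polynomial $\tH_\mu$. All of these modules lie in one polynomial ring, so it is natural to ask how they intersect. Bergeron and Garsia~\cite{BG} reported from computer data that the modules indexed by the immediate predecessors of a partition behave like a Boolean lattice, and that the same appears to be true for the immediate successors. Their heuristics are known as \emph{science fiction}. The predecessor case has been studied through special shapes~\cite{Armon, KM2}, symmetric function identities~\cite{KLO} and fusion products~\cite{KM1}. Guo, Kang and Xiong~\cite{GKX} proved Butler's conjecture, which is the Schur-positivity statement for two partitions. Guo, Kang, Su and Xiong~\cite{GKSX} then proved distributivity and the $n!/k$ conjecture for predecessors. Kim and Oh~\cite{KO} have proposed intersection formulas in which several corners are removed at once. Three or more successors of a partition are never predecessors of a common partition, and to our knowledge the lattice structure for successors has remained open.

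In a different setting, Dahlberg, She and van Willigenburg~\cite{DSvW} showed that the difference of two distinct chromatic symmetric functions of the same degree is never Schur-positive. They replaced the difference by a weighted subtraction that cancels the coefficient of $s_{(1^n)}$, and established positivity along chains of such subtractions. Applied to two Macdonald polynomials and rescaled, their subtraction is the older expression of Butler. In this paper we iterate this expression over the successors of a partition. The successors span a projective space in the Hilbert scheme, and each subtraction corresponds to a hyperplane section of it. Taking these sections reduces our problem to one cohomology group, which we show vanishes.

Studying intersections of Garsia--Haiman modules on the Hilbert scheme goes back to Chang and Haiman, as reported in~\cite{BG}, and the closest work to ours is~\cite{GKSX}. The predecessors of a partition lie in one fibre of the correspondence that adds a single point. For $d$ successors we instead add $d-1$ points at once, all on a line. This needs a new vanishing theorem, which we derive from the full strength of Haiman's polygraph theorem.

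Section~\ref{sec:background} collects the definitions and the results that we cite. Section~\ref{sec:line} studies the correspondence that adds points on a line and proves the vanishing theorem, Theorem~\ref{thm:vanishing}. In Section~\ref{sec:space} we lift the weighted subtractions to exact sequences and decompose the Procesi bundle in Theorem~\ref{thm:split}. Our main results are in Section~\ref{sec:lattice}. Theorem~\ref{thm:main} gives the common basis and the characters of all the pieces of the lattice. Theorem~\ref{thm:dimension} shows that one, two, three, four or five successor modules intersect in dimension $n!$ times $1$, $\frac12$, $\frac5{12}$, $\frac38$ or $\frac{251}{720}$ respectively, and gives the general formula. We end with some questions in Section~\ref{sec:further}.

\section{Background}
\label{sec:background}

In this section we recall Garsia--Haiman modules, define our iterated subtractions, and state the geometric results that we use. We work over $\C$ and write $[n]=\{1,\ldots,n\}$.

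We identify a partition $\mu\vdash n$ with its set of {\it cells} $(i,j)$, where $i\geq0$ and $0\leq j<\mu_{i+1}$. The cell $(i,j)$ has monomial $x^iy^j$ in $A=\C[x,y]$ and {\it weight} $t^iq^j$. Let $T_\mu$ be the product of the weights of the cells of $\mu$. If $\mu$ is obtained from $\kappa$ by adding one cell, then $\mu$ is a {\it successor} of $\kappa$ and $\kappa$ is a {\it predecessor} of $\mu$.

The group $\fS_n$ acts diagonally on $R_n=\C[x_1,y_1,\ldots,x_n,y_n]$. Let
$$\Delta_\mu=\det(x_r^iy_r^j)_{r\in[n],\,(i,j)\in\mu}.$$
The {\it Garsia--Haiman module} $M_\mu\subseteq R_n$ is the span of all partial derivatives of $\Delta_\mu$. It is the orthogonal complement of the ideal $J_\mu=\{f: f(\partial)\Delta_\mu=0\}$ under the pairing $\langle f,g\rangle=(f(\partial)g)(0)$. We write $\Frob$ for the bigraded Frobenius characteristic, with $t$ recording the $x$-degree and $q$ the $y$-degree. Haiman~\cite{H01} proved that $\Frob M_\mu=\tH_\mu$. For a symmetric function $F$ let $\down F$ be the result of applying $\omega$ and inverting $q$ and $t$. It is standard, see~\cite{BG}, that
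\begin{equation}\label{eq:basic}
[s_{(n)}]\tH_\mu=1,\qquad [s_{(1^n)}]\tH_\mu=T_\mu,\qquad \tH_\mu=T_\mu\,\down\tH_\mu .
\end{equation}
We call $F$ {\it Schur-positive} if its Schur coefficients lie in $\mathbb{N}[q,t]$.

All $\tH_\mu$ with $\mu\vdash n$ agree at $q=t=1$, so a nonzero difference of two of them is never Schur-positive. The remedy of~\cite{DSvW} is to replace $F-G$ by
$$F-\frac{[s_{(1^n)}]F}{[s_{(1^n)}]G}\,G .$$
For $\tH_\lambda$ and $\tH_\mu$ this is $\tH_\lambda-(T_\lambda/T_\mu)\tH_\mu$. Dividing by $1-T_\lambda/T_\mu$ restores the coefficient of $s_{(n)}$ to $1$, and we can then subtract again with the weights given below.

\emph{Throughout the paper $\kappa\vdash n-1$, and $\mu^{(1)},\ldots,\mu^{(d)}$ are distinct successors of $\kappa$}, not necessarily all of them. The monomials $T_i=T_{\mu^{(i)}}$ are distinct. For nonempty $S\subseteq[d]$ define
\begin{equation}\label{eq:Psi}
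\Psi_S=\sum_{i\in S}\tH_{\mu^{(i)}}\prod_{j\in S\setminus\{i\}}\frac{1}{1-T_i/T_j}.
\end{equation}
This is the value at $0$ of the polynomial of degree less than $|S|$ that sends $T_i$ to $\tH_{\mu^{(i)}}$ for $i\in S$. By Neville's recursion for interpolation it is determined by $\Psi_{\{i\}}=\tH_{\mu^{(i)}}$ and the {\it weighted subtractions}
\begin{equation}\label{eq:subtraction}
\Psi_S=\frac{\Psi_{S\setminus\{j\}}-(T_i/T_j)\Psi_{S\setminus\{i\}}}{1-T_i/T_j}\qquad(i,j\in S,\ i\neq j).
\end{equation}

\begin{example}\label{ex:21}
The successors of $(2,1)$ are $(3,1)$, $(2,2)$ and $(2,1,1)$, with $T_1=q^3t$, $T_2=q^2t^2$ and $T_3=qt^3$. We get
\begin{align*}
\Psi_{\{1,2\}}&=s_{(4)}+(q+t)s_{(3,1)}+q^2s_{(2,2)}+qt\,s_{(2,1,1)},\\
\Psi_{\{1,2,3\}}&=s_{(4)}+(q+t)s_{(3,1)}+qt\,s_{(2,1,1)}.
\end{align*}
The second of these has dimension $10$, rather than $4!/3$.
\end{example}

The {\it Hilbert scheme} $H_n$ of ideals $I\subseteq A$ of colength $n$ is smooth of dimension $2n$, and is projective over the affine variety $(\C^2)^n/\fS_n$. The {\it points} of $I$ are the points of $V(I)$ counted with multiplicity. The torus $(\C^*)^2$ acts on $H_n$. Its fixed points are the ideals $I_\mu$ spanned by the monomials outside $\mu$, and every orbit has one of them in its closure. The tautological bundle $B_n$ has fibre $A/I$, and $\cO(1)=\det B_n$ is ample. The {\it isospectral Hilbert scheme} $X_n\subseteq H_n\times(\C^2)^n$ is the reduced scheme of ideals together with an ordering of their points. The {\it Procesi bundle} $P_n$ is the direct image of $\cO_{X_n}$ on $H_n$. It is a quotient of $R_n\otimes\cO$ and has $\cO$ as a direct summand. We use the same symbol for a bundle and its pullbacks.

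The {\it nested Hilbert scheme} $H_{n-1,n}$ of pairs $I\subseteq I'$ of colengths $n$ and $n-1$ is smooth and irreducible of dimension $2n$, see~\cite[Section 3.5]{H01}. Let $\pi:H_{n-1,n}\to H_n$ be the projection.

\begin{theorem}[Haiman~\cite{H01} Section 3, and~\cite{H02} Theorem 2.1]\label{thm:haiman}
The following hold.
\begin{enumerate}[(i)]
\item $P_n$ is locally free of rank $n!$, and its fibre at $I_\mu$ is the quotient $R_n/J_\mu$.
\item $P_n^*\cong P_n(-1)$ as vector bundles.
\item $R\pi_*P_{n-1}=P_n$, where $x_n,y_n$ act as the coordinates of the extra point.
\item The natural map $R_n^{\fS_n}\otimes A^{\otimes l}\to H^0(H_n,B_n^{\otimes l})$ is surjective for all $l\geq0$.
\end{enumerate}
\end{theorem}

For a function $f:[l]\to[N]$ let $W_f\subseteq(\C^2)^{N+l}$ be the subspace of points $(p_1,\ldots,p_N,p_{f(1)},\ldots,p_{f(l)})$, where $p_j=(x_j,y_j)$. The {\it polygraph} is the reduced union of all the $W_f$.

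\begin{theorem}[Haiman~\cite{H01} Section 4, Theorem 4 of the arXiv version]\label{thm:polygraph}
For integers $m$, $0\leq r\leq N$ and $0\leq a\leq l$, consider the reduced union of the subspaces $W_f\cap V(x_j:j\in T)$ over all $f$ and all $T\subseteq[N]$ with $|(T\cap[r])\setminus f([a])|\geq m$. The coordinate ring of the polygraph is a free $\C[y_1,\ldots,y_N]$-module, with a basis such that the ideal of each of these unions is spanned by a subset of the basis.
\end{theorem}

Taking $m=r=N-n$ and relabelling gives the case that we need.

\begin{corollary}\label{cor:polygraph}
Let $n\leq N$ and $a\leq l$. Let $Z$ be the reduced union of the subspaces $W_f\cap V(x_{n+1},\ldots,x_N)$ over all $f:[l]\to[N]$ with $f([a])\subseteq[n]$. Then $\C[Z]$ is a free $\C[y_1,\ldots,y_N]$-module.
\end{corollary}

Lastly we need a description of sheaves on projective space.

\begin{theorem}[Beilinson~\cite{Bei}]\label{thm:beilinson}
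For a coherent sheaf $F$ on $\PP^r$ there is a natural spectral sequence with $E_1^{-j,p}=H^p(F(-j))\otimes\Omega^j(j)$ for $0\leq j\leq r$, converging to $F$ in degree zero. Also, $\Ext^1(\Omega^i(i),\Omega^j(j))=0$ for $0\leq i,j\leq r$.
\end{theorem}

\section{Properties of the correspondence that adds points on a line}
\label{sec:line}

In this section we study the scheme
$$Y=Y_{n,N}=\{(I,I')\in H_N\times H_n:\ xI'\subseteq I\subseteq I'\},$$
where $0\leq n\leq N$. It is a coarser version of the parabolic flag Hilbert scheme of Carlsson, Gorsky and Mellit~\cite{CGM}. We find its dimension, bound the fibres of the projection $\pi:Y\to H_N$, give its equations, and then prove our vanishing theorem. Put $k=N-n$. On $Y$ there is an exact sequence
\begin{equation}\label{eq:L}
0\to L\to B_N\to B_n\to0,
\end{equation}
where $L$ has fibre $I'/I$ and rank $k$.

We will use the following {\it product structure}. Suppose that the points of $I$ fall into two groups, of sizes $N_1$ and $N_2$, with no $y$-coordinate in common. Then \'etale locally near $I$ the scheme $H_N$ is $H_{N_1}\times H_{N_2}$, and $Y$ is the disjoint union of the products $Y_{n_1,N_1}\times Y_{n_2,N_2}$ with $n_1+n_2=n$. On such a product the tautological bundles are the direct sums of those of the factors. The pullback of $X_n$ is a disjoint union of copies of the pullback of $X_{n_1}\times X_{n_2}$, one for each $n_1$-element subset of $[n]$, by~\cite[Section 3.3]{H01}.

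\begin{lemma}\label{lem:smooth}
The scheme $Y$ is smooth of pure dimension $N+n$. The locus where all points of $I$ lie on the line $y=0$ has dimension at most $n$. The locus where the $N$ points of $I$ have distinct $y$-coordinates is dense.
\end{lemma}

\begin{proof}
As in~\cite{CGM} we realize $Y$ as a fixed locus. Put $x=u^2$, so that $\C[u,y]=A\oplus uA$. The subspace $I\oplus uI'$ is an ideal exactly when $xI'\subseteq I\subseteq I'$, and the same holds in families. Hence $Y$ is open and closed in the fixed scheme of the involution $u\mapsto-u$ on the Hilbert scheme of $N+n$ points in the $(u,y)$-plane. In particular it is smooth.

Every component of $Y$ contains a monomial ideal. Take a cell of its diagram with $\alpha$ cells beyond it in the $u$-direction and $\beta$ cells beyond it in the $y$-direction. By~\cite{ES} this cell contributes two tangent directions to the Hilbert scheme, on which $(u,y)\mapsto(\tau_1u,\tau_2y)$ acts by
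$$\tau_1^{\alpha+1}\tau_2^{-\beta}\qquad\text{and}\qquad\tau_1^{-\alpha}\tau_2^{\beta+1}.$$
The first is tangent to $Y$ exactly when $\alpha$ is odd, and the second exactly when $\alpha$ is even. So $\dim Y=N+n$. Along each line of cells in the $u$-direction, the values of $\alpha$ are a rearrangement of the exponents of $u$. Thus exactly $n$ cells have $\alpha$ odd.

An ideal supported on $y=0$ has a limit under $(\tau_1,\tau_2)=(\tau,\tau^{-1})$ as $\tau\to0$. The attracting directions for this subgroup are those of the first kind, so each of its finitely many attracting cells in $Y$ has dimension $n$. This proves the second claim. By the product structure and translation in $y$, the locus where the points have exactly $r$ distinct $y$-coordinates has dimension at most $n+r$. This proves the third.
\end{proof}

\begin{lemma}\label{lem:fibres}
If $N\geq4$, then every fibre of $\pi:Y\to H_N$ has dimension at most $N-3$.
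\end{lemma}

\begin{proof}
Since $\pi$ is proper and torus-equivariant, it is enough to consider the fibre over a monomial ideal $I_\nu$. This fibre consists of the $k$-dimensional $y$-stable subspaces of the kernel $M$ of $x$ on $A/I_\nu$. The case $k=0$ is trivial. If $k\geq3$, then the fibre has dimension at most $n\leq N-3$ by Lemma~\ref{lem:smooth}.

Let $c$ be the number of corners of $\nu$. It is the dimension of the socle of $A/I_\nu$, and $N\geq\binom{c+1}{2}$. If $k=1$, then the fibre has dimension $c-1\leq N-3$.

Let $k=2$. The subspaces contained in the socle occur only for $c\geq2$, and form a family of dimension $2(c-2)\leq\binom{c+1}2-3$. Every other subspace is generated by one element of $M$, and has a two-dimensional set of generators. These subspaces form a family of dimension at most $\dim M-2$. This is at most $N-3$ unless $M=A/I_\nu\cong\C[y]/(y^N)$, in which case the fibre is a point.
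\end{proof}

Next we give equations for $Y$. Let $G$ be the smooth variety of triples $(I,L,\theta)$, where $I\in H_N$, $L$ is a $k$-dimensional subspace of $A/I$, and $\theta\in\End L$. Let $\iota:L\to B_N$ be the inclusion, and let $\cE$ be the kernel of the map of bundles
\begin{equation}\label{eq:E}
\Hom(L,B_N\oplus B_N\oplus\cO)\to\Hom(L,B_N),\qquad(\xi,\eta,\zeta)\mapsto y\xi-\xi\theta-x\eta+\zeta\cdot1 .
\end{equation}

\begin{lemma}\label{lem:equations}
The sheaf $\cE$ is a vector bundle, and $\sigma=(x\iota,\ y\iota-\iota\theta,\ 0)$ is a regular section of $\cE$ whose zero scheme is $Y$.
\end{lemma}

\begin{proof}
At a point of $G$, a functional that kills the image of~\eqref{eq:E} is a linear map $\psi:A/I\to L$ with $\psi y=\theta\psi$, $\psi x=0$ and $\psi(1)=0$. Such a map is zero, because $1$ generates $A/I$. So~\eqref{eq:E} is surjective and $\cE$ is a bundle of rank $k(N+1)$.

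Since $x$ and $y$ commute, $\sigma$ lies in $\cE$. It vanishes exactly when $L$ is an ideal killed by $x$ and $\theta=y|_L$, so its zero scheme is $Y$. As $\dim G=2N+kN$, Lemma~\ref{lem:smooth} shows that $Y$ has codimension $k(N+1)$ in $G$. Hence $\sigma$ is regular.
\end{proof}

For $a\geq0$ write $\cF_a=P_n\otimes B_n^{\otimes a}$, a vector bundle on $Y$. Let $\cC_a$ be the image of the natural map
$$R_n\otimes B_N^{\otimes a}\to\pi_*\cF_a .$$
This is a coherent sheaf on $H_N$. The ring $\Sigma=\C[y_1,\ldots,y_N]^{\fS_N}$ acts on it through the regular functions on $H_N$.

\begin{lemma}\label{lem:flat}
The sheaf $\cC_a$ is flat over $\Sigma$.
\end{lemma}

\begin{proof}
For $l\geq0$ consider the natural map
$$R_N^{\fS_N}\otimes R_n\otimes A^{\otimes(a+l)}\to H^0(H_N,\cC_a\otimes B_N^{\otimes l})\subseteq H^0(Y,\cF_a\otimes B_N^{\otimes l}),$$
and call its image $\Gamma_l$. By Lemma~\ref{lem:smooth}, a section on the right is zero if it vanishes wherever $I$ has $N$ distinct points. At such a point of $Y$, the ideal $I'$ selects $n$ of the points and the other $k$ lie on $x=0$. The fibre of $\cF_a\otimes B_N^{\otimes l}$ is then the ring of functions on the following data: an ordering of the $n$ selected points, a list of $a$ selected points, and a list of $l$ arbitrary points of $I$.

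Let $Z$ be the arrangement of Corollary~\ref{cor:polygraph}, with $a+l$ in place of $l$. It follows that $\Gamma_l$ is the subring of $\C[Z]$ generated by $R_N^{\fS_N}$, by $R_n$, and by the coordinates of the last $a+l$ points. Let $\fS_k$ permute $p_{n+1},\ldots,p_N$. By Weyl's theorem the invariant polynomials in these $k$ points are generated by the sums $\sum_{j>n}x_j^ry_j^s$. Each such sum is an element of $R_N^{\fS_N}$ minus an element of $R_n$. Hence $\Gamma_l=\C[Z]^{\fS_k}$. This is a direct summand of the free $\Sigma$-module $\C[Z]$, so it is flat over $\Sigma$.

Now let $l=Nm$, and let $(\fS_N)^m$ permute the last $l$ tensor factors in $m$ blocks. The component of $B_N^{\otimes l}$ that is alternating in each block is $\cO(m)$. So the alternating component of $\Gamma_l$ is a $\Sigma$-flat submodule of $H^0(\cC_a(m))$.

We claim that it is all of $H^0(\cC_a(m))$ for large $m$. The sheaf $\cC_a$ is generated by a finite-dimensional subspace $C$ of $R_n\otimes A^{\otimes a}$. By Serre vanishing $C\otimes H^0(\cO(m))\to H^0(\cC_a(m))$ is surjective for large $m$. By Theorem~\ref{thm:haiman}(iv), $H^0(\cO(m))$ is the image of the alternating component of $R_N^{\fS_N}\otimes A^{\otimes l}$. This proves the claim.

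Thus $H^0(\cC_a(m))$ is flat over $\Sigma$ for all large $m$. On the affine open set where a section of $\cO(1)$ is nonzero, the sections of $\cC_a$ are a direct limit of these modules. Such open sets cover $H_N$, so $\cC_a$ is flat.
\end{proof}

We can now prove the vanishing theorem. The last step of the proof adapts the argument by which Haiman proves Theorem~\ref{thm:haiman}(iii).

\begin{theorem}\label{thm:vanishing}
For all $0\leq n\leq N$ and $a\geq0$ we have $R^i\pi_*\cF_a=0$ for $i>0$, and the map $R_n\otimes B_N^{\otimes a}\to\pi_*\cF_a$ is surjective.
\end{theorem}

\begin{proof}
We induct on $N$. The case $n=N$ is trivial. If $n\leq1$, then $Y$ is a closed subscheme of $H_N\times(\C^2)^n$ and $\cF_a$ is $\cO$ or $0$, so the statement is clear. For $N\leq3$ this leaves only $(n,N)=(2,3)$.

In that case $Y$ is the divisor $x_3=0$ in $H_{2,3}$, so Theorem~\ref{thm:haiman}(iii) gives $R\pi_*\cF_0=P_3/x_3P_3$. This sheaf is generated by $R_2$, because $y_1+y_2+y_3$ is a function on $H_3$. This settles $a=0$.

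Next, $\pi$ factors as the map $Y\to H_3\times\C$ that records $y_3$, followed by an affine map. The scheme-theoretic fibres of the first map are the projective spaces of socles. They have dimension at most one, and $L$ restricts to $\cO(-1)$ on them. Since $\cF_a$ is globally generated, $H^1$ of $\cF_a\otimes L$ vanishes on these fibres. As $H^1$ is right exact in dimension at most one, it also vanishes on their infinitesimal neighbourhoods. So $R^1\pi_*(\cF_a\otimes L)=0$ by the theorem on formal functions. Tensoring~\eqref{eq:L} with $\cF_a$ now gives the statement for $a+1$ from the statement for $a$.

Now let $N\geq4$, and let $D\subseteq H_N$ be the locus where all points have the same $y$-coordinate. Regard both sides of the theorem as sheaves on $H_N\times(\C^2)^n$, where the statement is \'etale local. Over the complement of $D$ it follows from the product structure, the K\"unneth formula and the inductive hypothesis.

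Let $O\subseteq H_N$ be an affine open set. The locus $D$ is the preimage of a line in the $N$-dimensional affine space $\operatorname{Spec}\Sigma$. So Lemma~\ref{lem:flat} gives
$$H^i_D(O,\cC_a)=0\qquad\text{for }i<N-1.$$
By Lemma~\ref{lem:smooth}, $\pi^{-1}D$ has codimension at least $N-1$ in the smooth scheme $Y$. Hence also
$$H^i_{\pi^{-1}D}(\pi^{-1}O,\cF_a)=0\qquad\text{for }i<N-1.$$
For $i\leq N-3$ we conclude that
$$H^i(O,\cC_a)\cong H^i(O\setminus D,\cC_a)\cong H^i(\pi^{-1}(O\setminus D),\cF_a)\cong H^i(\pi^{-1}O,\cF_a).$$
Thus $\cC_a=\pi_*\cF_a$, and $R^i\pi_*\cF_a=0$ for $0<i\leq N-3$. For larger $i$ the vanishing follows from Lemma~\ref{lem:fibres}.
\end{proof}

Let $K$ be the kernel of $R_n\otimes\cO\to P_n$. It is a flat quasi-coherent sheaf on $H_n$. The defining sequence stays exact under pullback, because $P_n$ is locally free.

\begin{corollary}\label{cor:K}
On $Y$ we have $R^i\pi_*(K\otimes L^{\otimes j})=0$ for $i>j\geq0$.
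\end{corollary}

\begin{proof}
Since $B_n^{\otimes a}$ is a summand of $\cF_a$, it has no higher direct images. By Theorem~\ref{thm:vanishing} the map $R_n\otimes\pi_*B_n^{\otimes a}\to\pi_*\cF_a$ is surjective. Hence $K\otimes B_n^{\otimes a}$ has no higher direct images. By~\eqref{eq:L}, $L^{\otimes j}$ is quasi-isomorphic to a complex in degrees $0,\ldots,j$ whose terms are sums of bundles $B_N^{\otimes(j-a)}\otimes B_n^{\otimes a}$. The result follows from the projection formula.
\end{proof}

\section{Properties of the projective space of successors}
\label{sec:space}

In this section we restrict $P=P_n$ to the projective space through the ideals of our successors. We first interpret the weighted subtractions there. We then follow them down to a single cohomology group, show that this group vanishes, and obtain a decomposition of $P$.

Let $\nu$ be the union of $\mu^{(1)},\ldots,\mu^{(d)}$, and let $V=I_\kappa/I_\nu$. The monomials of the $d$ added cells form a basis of $V$. They are minimal generators of $I_\kappa$, so $x$ and $y$ act as zero on $V$. Hence every hyperplane $L\subseteq V$ is $I/I_\nu$ for an ideal $I\in H_n$. These ideals form a projective space
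$$\PP=\{I\in H_n: I_\nu\subseteq I\subseteq I_\kappa\}\cong\PP^{d-1}.$$
On $\PP$ the bundle $B_n$ is an extension of the trivial bundle $A/I_\kappa$ by the line bundle $V/L$. Thus $\cO(1)=\det B_n$ restricts to the hyperplane bundle.

The space $H^0(\PP,\cO(1))$ has a basis $z_1,\ldots,z_d$, where $z_i$ has weight $T_i$. The ideal $I_{\mu^{(i)}}$ is the $i$-th coordinate point. For nonempty $S\subseteq[d]$, the coordinate subspace $\PP_S$ where $z_j=0$ for $j\notin S$ is the space given by the same construction for the successors indexed by $S$.

For a flat sheaf $F$ and $j\in S$ with $|S|\geq2$, multiplication by $z_j$ gives an exact sequence
\begin{equation}\label{eq:hyperplane}
0\to F(-1)|_{\PP_S}\to F|_{\PP_S}\to F|_{\PP_{S\setminus\{j\}}}\to0 .
\end{equation}
This is the lift of the weighted subtraction, in the following sense. For an equivariant vector bundle $F$ write $\chi_S(F)=\sum_p(-1)^p\Frob H^p(\PP_S,F)$.

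\begin{lemma}\label{lem:euler}
The function $\Psi_S$ is obtained from $\chi_S(P^*)$ by inverting $q$ and $t$.
\end{lemma}

\begin{proof}
For $|S|=1$ this is Theorem~\ref{thm:haiman}(i). Otherwise~\eqref{eq:hyperplane} gives
$$\chi_{S\setminus\{j\}}(P^*)=\chi_S(P^*)-T_j\,\chi_S(P^*(-1))$$
for each $j\in S$. Eliminating the last term between two indices $i$ and $j$, we get
$$\chi_{S\setminus\{j\}}(P^*)-(T_j/T_i)\,\chi_{S\setminus\{i\}}(P^*)=(1-T_j/T_i)\,\chi_S(P^*).$$
After inverting $q$ and $t$ this is~\eqref{eq:subtraction}.
\end{proof}

To turn these Euler characteristics into modules we need control of the individual cohomology groups. The next lemma transfers Corollary~\ref{cor:K} to $\PP$.

\begin{lemma}\label{lem:spectral}
Let $d\geq2$. There is a vector bundle $\cN$ on $\PP$, which is a direct sum of $L(-1)$ and copies of $L$, and a spectral sequence
$$E_2^{p,-j}=H^p(\PP,K\otimes\ext^j\cN)\qquad(p,j\geq0)$$
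whose limit is zero in every positive total degree $p-j$.
\end{lemma}

\begin{proof}
Take $N=|\nu|$, so that $k=d-1$, and use the embedding $Y\subseteq G$ of Lemma~\ref{lem:equations}. Let $\widetilde\PP\subseteq G$ consist of the triples $(I_\nu,L,\theta)$ with $L\subseteq V$. This is the total space of $\End L$ over $\PP$. Regard $K$ as a sheaf on $Y$. Our spectral sequence is the hypercohomology spectral sequence of the complex
$$\mathcal{K}=K\otimes^{\mathbf L}_{\cO_G}\cO_{\widetilde\PP}.$$

We first show that $\mathcal K$ has no hypercohomology in positive degrees. Put $C=(A/I_\nu)/V$. Inside the fibre of $G\to H_N$ over $I_\nu$, the variety $\widetilde\PP$ is the zero scheme of a regular section of $\Hom(L,C)$. So on that fibre $\cO_{\widetilde\PP}$ has a Koszul resolution with $\ext^j(L\otimes C^*)$ in degree $-j$. Since $G\to H_N$ is flat, the projection formula shows that the $j$-th term contributes the complex
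$$\Bigl(R\pi_*\bigl(K\otimes\ext^j(L\otimes C^*)\bigr)\otimes^{\mathbf L}\C_{I_\nu}\Bigr)[j]$$
to $R\Gamma(\mathcal K)$, where $\C_{I_\nu}$ is the residue field at $I_\nu$. The bundle $\ext^j(L\otimes C^*)$ is a summand of a sum of copies of $L^{\otimes j}$. By Corollary~\ref{cor:K} this complex therefore has no cohomology in positive degrees, and so neither does $R\Gamma(\mathcal K)$.

We next find the cohomology sheaves of $\mathcal K$. As $K$ is flat on $Y$, the sheaf in degree $-j$ is $K\otimes\Tor_j^{\cO_G}(\cO_Y,\cO_{\widetilde\PP})$. By Lemma~\ref{lem:equations} the Tor sheaves are the Koszul homology of $\sigma|_{\widetilde\PP}$.

Since $x$ kills $V$, the rule $\theta'\mapsto(0,\iota\theta',0)$ embeds $\End L$ as a subbundle of $\cE|_{\widetilde\PP}$. Since $y$ also kills $V$, we have $\sigma|_{\widetilde\PP}=(0,-\iota\theta,0)$. This is a regular section of that subbundle, and its zero scheme is the zero section $\PP$. Hence
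$$\Tor_j^{\cO_G}(\cO_Y,\cO_{\widetilde\PP})=\ext^j\cN,\qquad\text{where }\cN=\bigl(\cE/\End L\bigr)^*\big|_{\PP}.$$

It remains to identify $\cN$. On $\PP$ we have $\theta=0$, so $\cE=\Hom(L,W)$ for the fixed vector space
$$W=\{(v,w,c)\in(A/I_\nu)^2\oplus\C:\ yv-xw+c=0\}.$$
This space contains $V$ through $w\mapsto(0,w,0)$. Therefore $\cE/\End L=\Hom(L,W/L)$. The bundle $W/L$ is the direct sum of $V/L\cong\cO(1)$ and the trivial bundle $W/V$, which gives the stated form of $\cN$.
\end{proof}

\begin{proposition}\label{prop:regular}
We have $H^p(\PP_S,K(-j))=0$ for all nonempty $S\subseteq[d]$ and all $p>j\geq0$.
\end{proposition}

\begin{proof}
Suppose not. Let $e\geq1$ be the largest value of $p-j$ over all triples $(S,p,j)$ with $j\geq0$ and $H^p(\PP_S,K(-j))\neq0$. Choose a triple that attains $e$ and has $j$ as small as possible. Since $p\geq1$ we have $|S|\geq2$.

We first use the chain of subtractions to show that $j=0$. If $j\geq1$, then for $i\in S$ the sequence~\eqref{eq:hyperplane} gives an exact sequence
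$$H^{p-1}(\PP_{S\setminus\{i\}},K(1-j))\to H^p(\PP_S,K(-j))\to H^p(\PP_S,K(1-j)).$$
The first group is zero by the minimality of $j$, and the last is zero by the maximality of $e$. This is a contradiction. So $j=0$. After discarding the successors outside $S$ we may assume that $\PP_S=\PP$ and $H^e(\PP,K)\neq0$.

We claim that for every integer $m$,
\begin{equation}\label{eq:bound}
H^p(\PP,K(m))=0\qquad\text{if }p>e+\max(-m,0).
\end{equation}
For $m\leq0$ this is the definition of $e$. For $m\geq1$ we induct on $m$. The Koszul complex of $z_1,\ldots,z_d$ resolves $\cO(m)$ by sums of $\cO(m-1-r)$ in degree $-r$, for $r\geq0$. If $p>e$, then all the groups $H^{p+r}(K(m-1-r))$ vanish by induction, and so does $H^p(K(m))$. This proves~\eqref{eq:bound}.

Now let $\cN$ be as in Lemma~\ref{lem:spectral}. The bundle $\ext^j\cN$ is a summand of a sum of bundles $L^{\otimes j}(-i)$ with $0\leq i\leq j$. Since $L$ is the kernel of a surjection $V\otimes\cO\to\cO(1)$, the bundle $L^{\otimes j}(-i)$ is quasi-isomorphic to a complex in degrees $0,\ldots,j$ whose term in degree $s$ is a sum of copies of $\cO(s-i)$. By~\eqref{eq:bound}, the group $H^{p-s}(K(s-i))$ vanishes when $p>e+\max(i,s)$. Therefore
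$$H^p(\PP,K\otimes\ext^j\cN)=0\qquad\text{if }p>e+j.$$

In the spectral sequence of Lemma~\ref{lem:spectral}, no differential arrives at position $(e,0)$. The differentials that leave it go to the positions $(e+j+1,-j)$ with $j\geq1$, and we have just shown that these terms are zero. So $H^e(\PP,K)\neq0$ survives to the limit in total degree $e\geq1$. This contradicts Lemma~\ref{lem:spectral}.
\end{proof}

Let $U=H^0(\PP,\cO(1))^*$, with the basis $u_1,\ldots,u_d$ dual to $z_1,\ldots,z_d$. Thus $u_i$ has weight $1/T_i$. Let $Q$ be the quotient of $U\otimes\cO$ by $\cO(-1)$. Its fibre at $I_{\mu^{(i)}}$ is $U/\C u_i$.

\begin{theorem}\label{thm:split}
The map $R_n\to H^0(\PP,P)$ is surjective. Moreover there are finite-dimensional $\mathbb Z^2$-graded $\fS_n$-modules $W_0,\ldots,W_{d-1}$ and an isomorphism
$$P|_\PP\cong\bigoplus_{m=0}^{d-1}W_m\otimes\ext^mQ$$
that is equivariant for the torus and for $\fS_n$.
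\end{theorem}

\begin{proof}
Consider $0\to K\to R_n\otimes\cO\to P\to0$ on $\PP$. By Proposition~\ref{prop:regular} we have $H^1(K)=0$, which gives the surjectivity. For $1\leq j\leq p$ we have $H^p(\cO(-j))=0$ and $H^{p+1}(K(-j))=0$. Hence
\begin{equation}\label{eq:Pregular}
H^p(\PP,P(-j))=0\qquad\text{for }1\leq j\leq p.
\end{equation}

Let $F=P(-1)|_\PP$ and $0\leq j\leq d-1$. By~\eqref{eq:Pregular} we have $H^p(F(-j))=0$ for $p>j$. By Serre duality and Theorem~\ref{thm:haiman}(ii), the dual of $H^p(F(-j))$ is $H^{d-1-p}(P(j-d))$. This vanishes for $p<j$, again by~\eqref{eq:Pregular}.

So the spectral sequence of Theorem~\ref{thm:beilinson} is concentrated in total degree zero. It gives an equivariant filtration of $F$ with quotients $H^j(F(-j))\otimes\Omega^j(j)$. The filtration splits by the second part of that theorem. It splits equivariantly because $(\C^*)^2\times\fS_n$ is reductive. Finally $\Omega^j(j)=\ext^jQ^*$, so $\Omega^j(j+1)$ is isomorphic to $\ext^{d-1-j}Q$ up to a character of the torus.
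\end{proof}

\section{Successors in the lattice of Garsia--Haiman modules}
\label{sec:lattice}

In this section we return to polynomials. We construct the common basis, find the characters of its parts, and then compute the dimensions of the intersections.

\begin{theorem}\label{thm:main}
Let $\mu^{(1)},\ldots,\mu^{(d)}\vdash n$ be distinct successors of one partition. There are bigraded $\fS_n$-submodules $M^S\subseteq R_n$, indexed by the nonempty subsets $S\subseteq[d]$, with the following properties.
\begin{enumerate}[(i)]
\item The sum of all the $M^S$ is direct, and for every $i$
$$M_{\mu^{(i)}}=\bigoplus_{S\ni i}M^S .$$
Hence the modules $M_{\mu^{(i)}}$ are spanned by subsets of one bihomogeneous basis of their sum, and they generate a distributive lattice.
\item There are Schur-positive functions $\Phi^{(1)},\ldots,\Phi^{(d)}$ such that
$$\Frob M^S=\frac{\Phi^{(|S|)}}{\prod_{j\notin S}T_j}.$$
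They are uniquely determined by the equations
\begin{equation}\label{eq:expansion}
\tH_{\mu^{(i)}}=\sum_{m=0}^{d-1}\Phi^{(d-m)}\,e_m\bigl(T_j^{-1}:j\neq i\bigr)\qquad(i\in[d]).
\end{equation}
\item For every nonempty $S$ we have
$$\Frob\bigcap_{i\in S}M_{\mu^{(i)}}=\Psi_S .$$
In particular every iterated weighted subtraction $\Psi_S$ is Schur-positive.
\end{enumerate}
\end{theorem}

\begin{proof}
For $0\leq m\leq d-1$ we have $H^0(\PP,\ext^mQ)=\ext^mU$. So Theorem~\ref{thm:split} gives a surjection of bigraded $\fS_n$-modules
$$\Theta:R_n\to\bigoplus_{m=0}^{d-1}W_m\otimes\ext^mU=\bigoplus_{\emptyset\neq S\subseteq[d]}\overline M^S,\qquad \overline M^S=W_{d-|S|}\otimes\bigwedge_{j\notin S}u_j .$$
Evaluation at $I_{\mu^{(i)}}$ is induced by $U\to U/\C u_i$. Its kernel is the sum of the $\overline M^S$ with $i\notin S$. By Theorem~\ref{thm:haiman}(i), the preimage of this sum under $\Theta$ is $J_{\mu^{(i)}}$.

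The pairing on $R_n$ is $\fS_n$-invariant, and is perfect in each bidegree. So the transpose of $\Theta$ embeds $\bigoplus_S(\overline M^S)^*$ in $R_n$. Let $M^S$ be the image of $(\overline M^S)^*$. Then
$$M_{\mu^{(i)}}=J_{\mu^{(i)}}^\perp=\bigoplus_{S\ni i}M^S,$$
which proves (i).

Representations of $\fS_n$ are self-dual, so $M^S$ and $\overline M^S$ are isomorphic in each bidegree. Put $\Phi^{(d-m)}=\Frob W_m$. This gives the formula for $\Frob M^S$, which shows that each $\Phi^{(d-m)}$ is Schur-positive. Summing over $S\ni i$ gives~\eqref{eq:expansion}. The determinant of this linear system is, up to sign, the Vandermonde determinant of the distinct monomials $T_i^{-1}$. So the solution is unique, which proves (ii).

For (iii) we may discard the successors outside $S$ and assume that $S=[d]$. By (i) the intersection is $M^{[d]}\cong W_0$. For $1\leq m\leq d-1$ the bundle $\ext^mQ^*=\Omega^m(m)$ has no cohomology. Hence $\chi_{[d]}(P^*)=\Frob W_0^*$ by Theorem~\ref{thm:split}, and Lemma~\ref{lem:euler} completes the proof.
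\end{proof}

Parts (i) and (ii) are the statements (I.23)--(I.25), (I.37) and (I.38) of~\cite{BG}, with successors in place of predecessors. The flip symmetry (I.30) of~\cite{BG} holds as well.

\begin{corollary}\label{cor:flip}
Let $i\in S$ and $S'=\{i\}\cup([d]\setminus S)$. Then $\Frob M^{S'}=T_i\,\down\Frob M^S$.
\end{corollary}

\begin{proof}
Substitute~\eqref{eq:expansion} into the last identity of~\eqref{eq:basic}, and use
$$T_i\,e_m(T_j:j\neq i)=T_1\cdots T_d\ e_{d-1-m}(T_j^{-1}:j\neq i).$$
By the uniqueness in Theorem~\ref{thm:main}(ii) we get $\Phi^{(m+1)}=T_1\cdots T_d\,\down\Phi^{(d-m)}$. Now take $m=d-|S|$, so that $|S'|=m+1$.
\end{proof}

\begin{example}
For the three successors in Example~\ref{ex:21} we have
\begin{align*}
\Phi^{(3)}&=s_{(4)}+(q+t)s_{(3,1)}+qt\,s_{(2,1,1)},\\
\Phi^{(2)}&=q^3t^3s_{(2,2)},\\
\Phi^{(1)}&=q^5t^5\bigl(s_{(3,1)}+(q+t)s_{(2,1,1)}+qt\,s_{(1^4)}\bigr).
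\end{align*}
Each of the three modules splits into pieces of dimensions $10$, $2$, $2$ and $10$.
\end{example}

To find the dimensions in general we need the Chern character of $P_n$. Let $\varphi$ be the multiplicative characteristic class whose value on a line bundle with first Chern class $h$ is $(e^h-1)/h$.

\begin{lemma}\label{lem:chern}
In the rational Chow ring of $H_n$ we have $\ch P_n=n!\,\varphi(B_n)$.
\end{lemma}

\begin{proof}
We induct on $n$, the case $n=1$ being trivial. Let $\iota:L\to B_n$ be the tautological line subbundle on $\PP(B_n)\times\C^2$, and let $(x_n,y_n)$ be the coordinates on $\C^2$. The map
$$B_n\oplus B_n\oplus\cO\to B_n,\qquad(v,w,c)\mapsto(y-y_n)v-(x-x_n)w+c$$
is surjective. Its kernel $\mathcal W$ is a bundle of rank $n+1$ with class $B_n+\cO$. The scheme $H_{n-1,n}$ is the zero scheme of the section $((x-x_n)\iota,(y-y_n)\iota,0)$ of $L^{-1}\otimes\mathcal W$. This section is regular, because $2n=(3n+1)-(n+1)$.

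So the virtual relative tangent bundle of $\pi:H_{n-1,n}\to H_n$ is
$$(L^{-1}\otimes B_n-\cO)+2\cO-L^{-1}\otimes(B_n+\cO)=\cO-L^{-1},$$
and its Todd class is $\varphi(L)$. By Theorem~\ref{thm:haiman}(iii), the Grothendieck--Riemann--Roch theorem~\cite[Theorem 15.2]{Fulton} and induction,
$$\ch P_n=\pi_*\bigl((n-1)!\,\varphi(B_{n-1})\varphi(L)\bigr)=(n-1)!\,\pi_*\pi^*\varphi(B_n).$$
Since $\pi$ is generically finite of degree $n$, this equals $n!\,\varphi(B_n)$.
\end{proof}

\begin{theorem}\label{thm:dimension}
If $\mu^{(1)},\ldots,\mu^{(d)}\vdash n$ are distinct successors of one partition, then
$$\dim\bigcap_{i=1}^dM_{\mu^{(i)}}=n!\int_0^1\prod_{j=1}^{d-1}\Bigl(1-\frac zj\Bigr)\,dz .$$
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:main}(iii) and Lemma~\ref{lem:euler}, the dimension is the Euler characteristic of $P^*$ on $\PP$. There $B_n$ is an extension of a trivial bundle by $\cO(1)$. With $h$ the hyperplane class, Lemma~\ref{lem:chern} gives
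$$\ch P^*|_\PP=n!\,\frac{1-e^{-h}}h=n!\int_0^1e^{-zh}\,dz .$$
By the Hirzebruch--Riemann--Roch theorem on $\PP^{d-1}$, the degree of $e^{-zh}$ times the Todd class is the polynomial
$$\binom{d-1-z}{d-1}=\prod_{j=1}^{d-1}\Bigl(1-\frac zj\Bigr).$$
Integrating over $z$ gives the result.
\end{proof}

\begin{remark}
The integrals are the Adams--Bashforth coefficients $1,\frac12,\frac5{12},\frac38,\frac{251}{720},\ldots$ of numerical analysis. For $d\geq3$ they exceed $1/d=\int_0^1(1-z)^{d-1}dz$. So although successors and predecessors generate lattices of the same shape, the $n!/k$ rule holds only for predecessors. The dimensions of the individual $M^S$ follow from Theorem~\ref{thm:dimension} by inclusion-exclusion.
\end{remark}

\section{Further directions}
\label{sec:further}

Suppose that any two partitions in some set differ by moving a single cell. Then the set consists either of predecessors of one partition or of successors of one partition. So Theorem~\ref{thm:main} and~\cite{GKSX} together show that the Garsia--Haiman modules of every such set generate a distributive lattice. It would be interesting to describe what the modules generate for larger sets, such as those obtained by adding two cells to a fixed partition.

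Our common basis is not explicit, since it depends on the choice of splitting in Theorem~\ref{thm:split}. Bergeron and Garsia also list an orthogonality property of the basis and a transversality property of its flips. They describe their full list of heuristics as only generically true, and we make no claim about these two properties. A combinatorial basis of the intersection would give objects counted by the numbers in Theorem~\ref{thm:dimension}, and a monomial expansion of $\Psi_S$.

Finally, Lemma~\ref{lem:euler} obtains each weighted subtraction by comparing two hyperplane sections. We do not know whether the weighted subtractions of chromatic symmetric functions in~\cite{DSvW} have a similar description.

\end{document}
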